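# Black holes from nearly flat vacuum data of vanishing critical size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth asymptotically flat vacuum data on $\mathbb R^3$ that contain no trapped surface, are uniformly close to Euclidean data, and develop a trapped sphere in arbitrarily short time. For any given $q>1$, the data are arbitrarily small in the scale-critical norm $B^{3/2}_{2,q}\times B^{1/2}_{2,q}$, together with any given number of angular derivatives. In particular, the bounded $L^2$ curvature theorem has no analogue in $H^{3/2}\cap L^\infty$, even under angular regularity. The proof uses nested weak gravitational waves to blue-shift two weak beams, which then collide.

## 1. Introduction

### 1.1. Einstein vacuum equations and the Cauchy problem

Initial data for the equations $\mathbf{Ric}(\mathbf g)=0$ consist of a Riemannian $3$-manifold $(\Sigma,g)$ and a symmetric $2$-tensor $k$ solving the constraints
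$$R_{scal}=|k|^2-(\operatorname{tr}k)^2,\qquad \operatorname{div}k=d\operatorname{tr}k .$$
Smooth data have a maximal globally hyperbolic development. A closed spacelike surface is *trapped* if both of its future null expansions are negative. If $\Sigma$ is not compact, a trapped surface forces the development to be future null incomplete [Pe].

The equations are invariant under $(g,k)\mapsto(g(\lambda x),\lambda k(\lambda x))$. This scaling preserves $\dot H^{3/2}\times\dot H^{1/2}$ and the Besov spaces $\dot B^{3/2}_{2,q}\times \dot B^{1/2}_{2,q}$.

### 1.2. Weak cosmic censorship and low regularity

Christodoulou's proof of weak cosmic censorship for spherical scalar fields [Ch2] relies on a small data theorem in a scale-invariant norm [Ch1]. Without symmetry, Klainerman, Rodnianski and Szeftel [KRS] control the time of existence by the $L^2$ norm of the curvature, which lies half a derivative above scaling. Czimek and Graf [CG], motivated by cosmic censorship, extended that theorem to spacelike-characteristic data.

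The question behind these works is whether a small data theorem holds at the scale-invariant level. Klainerman's strong stability conjecture asks for one; see [SW, §1.4]. Conversely, Luk and Moschidis [LM, Problems 2.1 and 2.2] ask whether small critical data can lead to trapped surfaces and incompleteness. Three results bear on the question.

- After Christodoulou's work [Ch3], An and Luk [AL] formed trapped surfaces from data that are small in $H^s$ for $s<3/2$ but large in $H^{3/2}$.
- Luk and Moschidis [LM] proved that data small in $B^{3/2}_{2,1}\times B^{1/2}_{2,1}$ contain no trapped surface.
- Shen and Wan [SW] proved that, for spherical scalar fields, small characteristic data of critical Sobolev regularity have complete developments.

### 1.3. The scale-critical Cauchy problem

We show that the vacuum equations behave differently from the spherical model. A precise version of the next statement is Theorem 2.1.

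**Theorem 1.1** (Main theorem, version 1). *For every $\eta>0$ there are smooth asymptotically flat vacuum data $(\mathbb R^3,g,k)$ without trapped surfaces such that*
$$\|g-e\|_{L^\infty}+\|\partial g\|_{H^{1/2}}+\|k\|_{H^{1/2}}<\eta,$$
*and whose future development contains a trapped sphere. The same holds with $H^{1/2}$ replaced by $B^{1/2}_{2,q}$ for any $q>1$, and with any finite number of angular derivatives added to the norm.*

*Remarks.*

1. The $L^\infty$ bound is essential to the meaning of the result. Since $H^{3/2}\not\subset L^\infty$, a small $H^{3/2}$ norm alone might only reflect degenerate coordinates. Here the initial slice is almost isometric to Euclidean space, and the trapped surface is created by the evolution.
2. Dilating the data makes them small in $\dot H^s\times\dot H^{s-1}$ for all $s$ in any given interval $[3/2,s_0]$. These norms therefore do not guarantee the stability of Minkowski space either.
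3. Among the critical $L^2$-based Besov spaces, only the space $q=1$ of [LM] remains a candidate for a small data theorem. We do not decide that case, nor the range $3/2<s<2$. We make no claim about completeness of null infinity.

The mechanism is a blue-shift. A gravitational wave of critical size $\varepsilon$, focusing at a point, changes the frequency of light arriving there by an amount *linear* in $\varepsilon$. We nest $N$ such waves at separated scales. Their effects add up to $N\varepsilon$, while their $B^{3/2}_{2,q}$ norm is only $N^{1/q}\varepsilon$. They accelerate two weak beams towards each other until the collision produces a trapped surface.

Several ingredients have precedents.

- The gap between $\ell^1$ and $\ell^2$ summation over scales is used for the Euler equations by Bourgain and Li [BL].
- The effect of a single wave is related to the refraction memory of [CFR].
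- Our trapped surface is a smoothed version of Penrose's surface for colliding shocks; see [EG]. Li [Li] recently constructed a piecewise smooth outer trapped surface in a collision of smooth vacuum beams.
- The waves are built by geometric optics [CB, To] and corrected to exact solutions in the manner of Guès [Gu].

## 2. Geometric setup and main results

We take $\Sigma=\mathbb R^3$, with Euclidean metric $e$ and balls $B_r$ about the origin. The rotation vector fields are denoted by $\Omega$, and derivatives act on Cartesian components. If $T$ is the future unit normal, then $k_{ij}=-\mathbf g(\mathbf D_iT,\partial_j)$. We fix an integer $m\ge0$ and put $l=m+10$.

### 2.1. Local data

We write $w=(g-e,k)$ and $\mathcal X=W^{1,4}\times L^4$. *Invariant* means invariant under the group $O(2)$ that fixes the $x^3$-axis.

We call $w$ *local data* if it is smooth, invariant and supported in $B_4$, solves the constraints on $B_3$, and satisfies
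$$\sum_{|I|\le l}\|\Omega^Iw\|_{\mathcal X}<c_0 ,$$
where $c_0$ is the constant of Lemma 3.1. The *spacetime of $w$* is the maximal development of its restriction to $B_3$.

We perturb local data by two kinds of terms, depending on a parameter $\delta\to0$.

**Negligible terms.** Let $\mathcal V_\delta$ consist of the fields $\Omega$, $\delta\partial_i$ and $\chi_*\partial_i$. Here $\chi_*$ is a smooth radial function that vanishes on $B_{3/4}$ and equals $1$ outside $B_1$. A family $u$ is *negligible* if
$$\|V^Iu\|_{\mathcal X}+\|V^I\partial u\|_{\mathcal X}\to0$$
for all products of at most $l+2$ fields in $\mathcal V_\delta$.

**Shells.** Put $d=|x|-\frac12$ and $\theta=x/|x|$. A *shell* is a pair
$$\big(\delta G_1(d/\delta,\theta),\ G_2(d/\delta,\theta)\big).$$
The tensors $G_i$ are tangent to the sphere $d=0$ and trace-free for the unperturbed metric. Their supports and $C^{l+2}$ norms are bounded as $\delta\to0$. The *amplitude* of the shell is the norm of $(G_1,G_2)$ in $H^{m+5}(\mathbb R\times S^2)$.

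For a shell of amplitude $a$ and $|I|\le m$, the tensor $W=\Omega^I(\partial g,k)$ satisfies
$$\|W\|_{L^\infty}\lesssim a,\qquad \|W\|_{L^2}\lesssim a\delta^{1/2},\qquad \|W\|_{H^1}\lesssim a\delta^{-1/2},\qquad\text{hence}\quad \|W\|_{B^{1/2}_{2,1}}\lesssim a. \tag{2.1}$$
A shell also tends to zero in $\mathcal X$, together with $l$ angular derivatives.

### 2.2. Regular points

Let $p$ be a point on the symmetry axis, in the future of $\Sigma$. Equip it with an orthonormal frame $(e_\alpha)$ in which $O(2)$ acts in the standard way. For $n\in S^2$, let $\gamma_n$ be the null geodesic from $p$ with initial velocity $-e_0+n^ie_i$.

We call $p$ *regular* if:

- every $\gamma_n$ reaches $\Sigma$;
- the map $(r,n)\mapsto\gamma_n(r)$, $r>0$, is an injective immersion up to and including $\Sigma$;
- the endpoints form a radial graph, the *section* of $p$, at $C^1$-distance less than $10^{-3}$ from the sphere $d=0$.

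Regularity is an open condition. A first null cut point is a conjugate point or an intersection of two generators [BEE, Theorem 9.15]. Hence the cone of a regular point is the boundary of its past.

Let $\Theta(n)\in S^2$ be the direction of the endpoint of $\gamma_n$, and let
$$b(n)=\mathbf g(\gamma_n',T)\big|_\Sigma .$$
Thus $b(n)$ is the initial frequency of the ray that arrives at $p$ with frequency $1$. The *size* of $p$ on $U\subset S^2$ is the largest of the $C^l$ norms of $b$, $1/b$, $\Theta$ on $U$ and of $\Theta^{-1}$ on $\Theta(U)$.

We shall use the function and vector field
$$\alpha(n)=\tfrac12(1-3n_3^2),\qquad Y(n)=-n_3(e_3-n_3n).$$
The flow $\Phi_\sigma$ of $Y$ and the function $\beta_\sigma=\exp\int_0^\sigma\alpha\circ\Phi_{\sigma'}\,d\sigma'$ are
$$\Phi_\sigma(n)=\frac{(e^\sigma n_1,e^\sigma n_2,n_3)}{|(e^\sigma n_1,e^\sigma n_2,n_3)|},\qquad \beta_\sigma(n)=e^{-\sigma}\big(e^{2\sigma}(n_1^2+n_2^2)+n_3^2\big)^{3/4}. \tag{2.2}$$
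Note that $\beta_\sigma=e^{-\sigma}$ at *both* poles. A change of Lorentz frame cannot produce this.

### 2.3. Main result

**Theorem 2.1** (Main theorem, version 2). *Let $1<q\le\infty$, $m\ge0$ and $\eta>0$. There are smooth vacuum data $(\mathbb R^3,g,k)$ with the following properties.*

1. **Smallness.** *Outside $B_\eta$ they are Schwarzschild data of mass less than $\eta$, and*
$$\sum_{|I|\le m}\Big(\|\Omega^I(g-e)\|_{L^\infty}+\|\Omega^I\partial g\|_{B^{1/2}_{2,q}}+\|\Omega^Ik\|_{B^{1/2}_{2,q}}\Big)<\eta .$$
2. **No initial trapping.** *The slice $\mathbb R^3$ contains no closed trapped surface.*
3. **Collapse.** *The maximal future development contains a trapped sphere. It also contains a future inextendible null geodesic that starts on $\Sigma$ with unit frequency and has affine length less than $\eta$.*

### 2.4. Proof of the main theorem

The proof rests on two propositions, established in Sections 5 and 6.

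**Proposition 2.2** (Blue-shift). *There is $\varepsilon_0>0$, depending only on $m$, with the following property. Let $w$ be local data and let $p$ be a regular point of size at most $K$ whose section is the sphere $d=0$. Let $0<\varepsilon\le\varepsilon_0$.*

*For all small $\delta$ there are local data $w'$ and a regular point $p'$ of $w'$ whose section is the same sphere. The difference $w'-w$ is a shell of amplitude at most $C(K)\varepsilon$ plus a negligible term. In $C^{l+1}(S^2)$,*
$$\Theta'=\Theta\circ\varphi+o(1),\qquad b'=e^{\varepsilon\alpha+O(\varepsilon^2)}\,b\circ\varphi+o(1),\qquad \varphi=\mathrm{id}+\varepsilon Y+O(\varepsilon^2). \tag{2.3}$$
*Here $o(1)$ refers to $\delta\to0$, and the constants in $O(\varepsilon^2)$ depend only on $m$.*

**Proposition 2.3** (Collision). *For every $a>0$ there are $\tau,\kappa>0$ with the following property. Let $w$ be local data and let $p$ be a regular point whose section is the sphere $d=0$. Assume that $(\Theta,b)$ is $\kappa$-close to $(\Phi_\tau,\beta_\tau)$ in $C^l$.*

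*For all small $\delta$ there are local data $w'$ such that $w'-w$ is a shell of amplitude at most $a$ plus a negligible term, and such that the future domain of dependence of $B_1$ contains a trapped sphere.*

We may assume $q<\infty$. Fix $a\ll\eta$, and let $\tau,\kappa$ be given by Proposition 2.3.

**Step 1. Iteration.** Start with flat data and the point at time $1/2$ above the origin, for which $\Theta=\mathrm{id}$ and $b=1$. Apply Proposition 2.2 $N$ times with $\varepsilon=\tau/N$. At each step take $\delta$ so small that the terms $o(1)$ are below $\varepsilon^2$.

Each map $\varphi$ is $O(\varepsilon)$-close to the identity in $C^{l+1}$. The chain rule and the discrete Grönwall inequality therefore bound the successive pairs $(\Theta_j,b_j)$ in $C^{l+1}$ in terms of $\tau$. Moreover, (2.3) is an Euler scheme for (2.2), so
$$\|(\Theta_j,b_j)-(\Phi_{j\varepsilon},\beta_{j\varepsilon})\|_{C^0}\le C(\tau)\varepsilon .$$
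By interpolation this difference tends to zero in $C^l$ as $N\to\infty$, uniformly in $j\le N$. For large $N$, all sizes are thus bounded by some $K(\tau)$, and Proposition 2.3 applies to the last point. Let $w$ be the resulting local data.

**Step 2. Norms.** At each step the previous data are fixed and smooth, while by (2.1) each dyadic piece of the new shell tends to zero with $\delta$. Hence the $q$-th powers of the Besov norms are subadditive, up to $o(1)$. Choosing the successive $\delta$ small gives
$$\sum_{|I|\le m}\|\Omega^I(\partial g,k)\|_{B^{1/2}_{2,q}}\le C(\tau)N^{1/q-1}+Ca .$$
Since $q>1$, this is $\ll\eta$ for large $N$.

With $N$ fixed, the choice of the parameters $\delta$ also makes the following as small as we wish:

- the norms $\|\Omega^I(g-e)\|_{L^\infty}$ for $|I|\le l$;
- the $C^1\times C^0$ norm of the sum of the negligible terms;
- the $H^{m+4}\times H^{m+3}$ norm of $w$ on $\{1<|x|<2\}$.

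**Step 3. The exterior.** Apply Theorem 3.2 with $s=m+4$ and a mass $\mu\ll\eta^2$. It extends $w|_{B_2}$ to smooth vacuum data on $\mathbb R^3$ that are Schwarzschild for $|x|\ge32$. This changes the norm in Theorem 2.1 by $O(\sqrt\mu)$ and preserves the trapped sphere.

**Step 4. No initial trapping.** On the shells, $|\partial g|+|k|\le C(\tau)$, while $g-e$ and its angular derivatives are arbitrarily small. The outgoing expansion of the coordinate spheres $S$ is therefore
$$\frac2{|x|}+\frac12\operatorname{tr}_S\partial_{|x|}g-\operatorname{tr}_Sk+o(1).$$
The shells contribute $o(1)$ to the two traces, because the $G_i$ are trace-free. In the gluing region the data are small in $C^1\times C^0$. So all coordinate spheres have positive outgoing expansion.

At a point of a closed surface where $|x|$ is maximal, the outgoing expansion is at least that of the coordinate sphere. No closed surface in $\Sigma$ is therefore trapped.

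**Step 5. Scaling.** By Penrose's theorem, some future inextendible null geodesic has finite affine length to the future of $\Sigma$. Rescale with $\lambda\gg1$. This divides all lengths by $\lambda$ and increases the norm by at most a universal factor. Theorem 2.1 follows. ∎

### 2.5. Organisation of the paper

- Section 3 contains two results on the constraints.
- Section 4 constructs a focusing wave on an arbitrary background.
- Sections 5 and 6 prove Propositions 2.2 and 2.3.

## 3. Prerequisite results

Write the constraints as $\mathcal C(w)=Pw-Q(w)=0$, where $P$ is the linearisation at $w=0$. With $\gamma=g-e$, $h=\gamma-(\operatorname{tr}\gamma)e$ and $\pi=k-(\operatorname{tr}k)e$, we have
$$Pw=(\partial_i\partial_jh_{ij},\ \partial_i\pi_{ij}).$$
The remainder $Q$ is a sum of terms $\partial(a(\gamma)\gamma W)$ and $a(\gamma)WW$, where $W=(\partial\gamma,k)$. For $w$ supported in $B_4$, it is a smooth map from a ball in $\mathcal X$ to $\mathcal Y=W^{-1,4}$, and it vanishes to second order.

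The *shadow* of a set is the union of the curves that start in it and whose velocity makes an angle at most $1/100$ with the outward radial direction. A subscript $j$ on a norm means that up to $j$ fields of $\mathcal V_\delta$ are applied.

**Lemma 3.1** (Correction of the constraints). *There is $c_0>0$ with the following property. Let $w$ be smooth and supported in $B_4$, and let $f$ be smooth and supported in $\{1/4\le|x|\le3\}$. Assume $\|w\|_{\mathcal X}+\|f\|_{\mathcal Y}\le2c_0$.*

*Then there is a smooth $u$, supported in $B_4$ and in the shadow of $\operatorname{supp}f$, such that*
$$\mathcal C(w+u)=\mathcal C(w)-f\quad\text{on }B_3 .$$
*It is invariant if $w$ and $f$ are. With constants depending only on $j$ and on a bound for $\|w\|_{\mathcal X,j}+\|f\|_{\mathcal Y,j}$,*
$$\|u\|_{\mathcal X,j}\lesssim\|f\|_{\mathcal Y,j},\qquad \|\partial u\|_{\mathcal X,j}\lesssim\|\partial f\|_{\mathcal Y,j}+(1+\|\partial w\|_{\mathcal X,j})\|f\|_{\mathcal Y,j}.$$

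*Proof.* We use the conic kernels of Mao and Tao [MT]. Let $\zeta\in C^\infty(S^2)$ have integral $1$, and put
$$E^i=\zeta(x/|x|)\,x^i|x|^{-3},\qquad E^{ij}=x^iE^j,\qquad E^{ij}_a=E^i\delta^j_a+E^j\delta^i_a-\partial_aE^{ij}.$$
Then $\partial_iE^i=\delta_0$ and $\partial_iE^{ij}=E^j$. Hence $\partial_i\partial_jE^{ij}=\delta_0$ and $\partial_iE^{ij}_a=\delta^j_a\delta_0$, so convolution with these kernels is a right inverse of $P$.

Split $f$ by a smooth partition of unity into narrow sectors. On each sector use a function $\zeta$ supported near the direction of that sector. Cut the result off between $B_3$ and $B_4$, and average the operator over $O(2)$.

This gives a pseudodifferential operator $\mathcal S$, of orders $-2$ and $-1$ on the two components. It maps $\mathcal Y$ to $\mathcal X$, and so do its iterated commutators with smooth vector fields. For $f$ vanishing on $B_{1/4}$, it satisfies $P\mathcal Sf=f$ on $B_3$, and $\mathcal Sf$ is supported in the shadow of $\operatorname{supp}f$.

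Solve
$$u=\mathcal S\big(Q(w+u)-Q(w)-f\big)$$
by contraction, among pairs supported in the shadow. Now differentiate this equation, using difference quotients. The highest derivative of $u$ is acted on by $I-\mathcal SQ'(w+u)$, which is invertible on $\mathcal X$. Every other term contains a lower derivative of $u$ or a derivative of $f$. Induction on the number of derivatives gives smoothness and both estimates. ∎

The next result is a special case of the obstruction-free gluing theorem of Mao, Oh and Tao [MOT, Theorem 1.7 and Remark 1.9]. To check its hypotheses, note that isotropic Schwarzschild data of mass $\mu$ have norm $O(\mu)$ on $\{32<|x|<64\}$, energy comparable to $\mu$, and no other charges.

**Theorem 3.2** ([MOT]). *Let $s>3/2$ and let $\mu>0$ be small. Every smooth solution of the constraints on $\{1<|x|<2\}$ that is sufficiently small in $H^s\times H^{s-1}$, depending on $\mu$, extends to a smooth solution on $\{|x|>1\}$. The extension is Schwarzschild of mass $\mu$ for $|x|\ge32$, and its norm on $\{1<|x|<64\}$ is $O(\sqrt\mu)$.*

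## 4. Construction of a focusing wave

Let $w$ be local data, with spacetime metric $\mathbf g_0$, and let $p$ be a regular point. We build a wave of thickness $\delta$ along the past cone of $p$. The threshold for its amplitude must be independent of $\mathbf g_0$, although the threshold for $\delta$ may depend on it.

### 4.1. Coordinates and symbol classes

Transport the frame in parallel along the geodesic $p(v)$ with initial velocity $e_0$. Assign the coordinates $(v,r,n)$ to $\exp_{p(v)}(r(-e_0+n))$. These are coordinates near the cone, away from its vertex, and $\ell=dv$ is null with $\ell^\sharp=\partial_r$.

Choose an invariant function $t$ near the cone that has timelike gradient, equals the normal coordinate $x^0$ near $p$, and has $\Sigma$ as a level set. To obtain one, first choose $t$ on the cone, decreasing along the past-directed generators. The values of $\partial_vt$ that make $dt$ timelike then form a half-line at each point, so local choices can be patched. Let $T$ be the unit normal of its level sets.

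Now divide all lengths by $\delta$. For $r\ge2$ use the chart $X=(v-r,\,rn)$. For $r\le1$ use normal coordinates at $p$, and interpolate in between; the two charts agree on the cone. We work in the slab $0\le v=X^0+r\le10$, up to slightly beyond $\Sigma$. There $\delta r$ is bounded.

Put $\rho=1+r$. Let $Z$ denote $\partial_v$, $r\partial_r$ or a rotation in $n$ when $r\ge2$, and any coordinate derivative when $r\le3$. We write $u\in\mathcal O_j(a)$ if the components of $u$ satisfy
$$|Z^Iu|\le\big(C_Ia+A_I(\delta\rho)^{1/2}\big)\rho^{-j}.$$
Constants denoted by $C$ are independent of the background, while constants denoted by $A$ may depend on it. Neither depends on $\delta$ or $\varepsilon$. For $a,a'\le1$ we have $\mathcal O_j(a)\mathcal O_{j'}(a')\subset\mathcal O_{j+j'}(aa')$.

With $\mathbf m$ the Minkowski metric,
$$\mathbf g_0-\mathbf m,\ \ T-\partial_0,\ \ dt-dX^0\ \in\ \mathcal O_0(0).$$
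For $r\ge2$, every coordinate derivative of $\mathbf g_0$, $T$ or $\ell$ gains a factor $\rho^{-1}$. Writing $\dot u=\partial_vu$, we therefore have
$$\mathbf Du=\ell\otimes\dot u+\mathcal O_{j+1}(a)\qquad\text{for }u\in\mathcal O_j(a). \tag{4.1}$$

### 4.2. The linear wave

Let $\Pi_\omega B$ be the trace-free part of the restriction of a symmetric tensor $B$ to $\omega^\perp$. A *profile* is a tensor
$$F(s,\omega)=F_0(s,\omega_3)\,\Pi_\omega(e_3\otimes e_3),$$
with $F_0$ smooth, supported in $0\le s\le2$, and $\int F_0\,ds=0$. Let $U\subset S^2$ be its angular support. Constants $C$ may depend on $F$.

The tensor
$$h^{lin}(X)=\varepsilon\int_{S^2}F(X^0+\omega\cdot X,\omega)\,d\omega$$
solves the linearised vacuum equations on Minkowski space and vanishes for $v\le0$. The argument of $F$ is $v-r(1-\omega\cdot n)$, and circular means about $n$ are smooth functions of $\omega\cdot n$. It follows that, for $r\ge2$,
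$$h^{lin}=\frac fr+\mathcal O_2(\varepsilon),\qquad f(v,n)=2\pi\varepsilon\int_0^vF(s,n)\,ds .$$
The tensor $f$ vanishes for $v\ge2$. In the slab, $h^{lin}$ is supported where $\operatorname{dist}(n,U)\le Cr^{-1/2}$.

A *screen tensor* is a symmetric trace-free tensor annihilated by $\ell^\sharp$ and $T$. Let $\pi$ be the projection onto screen tensors, and put
$$\mathcal TK=\pi\mathbf D_{\ell^\sharp}K+\tfrac12(\Box v)K .$$
Here $\Box v=\partial_r\log J$, where $J=r^2(1+\mathcal O_0(0))$ is the area density of the cones.

Let $H$ be $J^{-1/2}$ times the parallel transport of $f$ from the vertex. Then
$$\mathcal TH=0,\qquad H=f/r+\mathcal O_1(0).$$
If $E\in\mathcal O_{j+1}(a)$ is a screen tensor and $j\ge2$, then integration along the generators from the far end solves $\mathcal TK=E$ with $K\in\mathcal O_j(a)$.

Fix a cutoff $\chi(r)$ that vanishes for $r\le2$ and equals $1$ for $r\ge3$.

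### 4.3. The approximate solution

**Lemma 4.1.** *For every $M$ there is an invariant metric $\mathbf g_a$ on the slab, equal to $\mathbf g_0$ for $v\le0$, such that*
$$\mathbf g_a=\mathbf g_0+h^{lin}+\chi\,(H-f/r)+\mathcal O_2(\varepsilon^2),\qquad \mathbf{Ric}(\mathbf g_a)\in\mathcal O_M(\varepsilon^2).$$
*The difference $\mathbf g_a-\mathbf g_0$ is supported where $\operatorname{dist}(n,U)\le Cr^{-1/2}$.*

*Proof.* Write $\ell\odot\xi=\frac12(\ell\otimes\xi+\xi\otimes\ell)$ and
$$\sigma(G)=\ell\odot\big(G(\ell^\sharp,\cdot)-\tfrac12(\operatorname{tr}G)\ell\big).$$
Every tensor $\ell\odot\xi$ equals $\sigma(G)$ for some $G$ depending algebraically on $\xi$.

*Two identities.* Let $\mathbf g=\mathbf g_0+H+\mathcal O_2(1)$. If $G\in\mathcal O_{j+1}(a)$ and $j\ge1$, then
$$\mathbf{Ric}(\mathbf g+G)=\mathbf{Ric}(\mathbf g)+\sigma(\ddot G)+\mathcal O_{j+2}(a). \tag{4.2}$$
If $K\in\mathcal O_j(a)$ is a screen tensor and $j\ge2$, then
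$$\mathbf{Ric}(\mathbf g+K)=\mathbf{Ric}(\mathbf g)-\partial_v\mathcal TK+\ell\odot\mathcal O_{j+1}(a)+\mathcal O_{j+2}(a). \tag{4.3}$$

To prove these, recall that the linearised Ricci tensor at $\mathbf g_0$ is
$$\mathbf{Ric}'(K)_{\mu\nu}=-\tfrac12\Box K_{\mu\nu}+\mathbf D_{(\mu}(\operatorname{div}K)_{\nu)}-\tfrac12\mathbf D_\mu\mathbf D_\nu\operatorname{tr}K+(\mathbf R*K)_{\mu\nu},$$
where $\mathbf R\in\mathcal O_2(0)$. Together with (4.1), this gives (4.2).

For a screen tensor $K$ we have $\operatorname{tr}K=0$, $\operatorname{div}K\in\mathcal O_{j+1}(a)$ and
$$\tfrac12\Box K=\big(\mathbf D_{\ell^\sharp}+\tfrac12\Box v\big)\dot K+\mathcal O_{j+2}(a).$$
The tensor $\mathbf D_{\ell^\sharp}K$ is trace-free and annihilated by $\ell^\sharp$, so it differs from its screen part by a term $\ell\odot\xi$. This proves the linear part of (4.3), which also holds for $j=1$.

The only nonlinear terms of order $j+1$ are bilinear in $H$ and $K$ and contain two factors $\ell$. Since $\ell$ has zero contraction with $H$, with $K$ and with itself, these terms are multiples of $\ell\otimes\ell$. This proves (4.3).

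*The first step.* Put $\mathbf g_1=\mathbf g_0+h^{lin}+\chi(H-f/r)$. For $r\ge3$ the perturbation is $H+(h^{lin}-f/r)$.

By the above and $\mathcal TH=0$, its linearised Ricci tensor has the form $\ell\odot\mathcal O_2+\mathcal O_3$. Each of the two terms differs from its Minkowskian counterpart by an element of $\mathcal O_2(0)$, respectively $\mathcal O_3(0)$. The Minkowskian terms add up to zero. The nonlinear terms lie in $(\ell\otimes\ell)\,\mathcal O_2(\varepsilon^2)+\mathcal O_3(\varepsilon^2)$. Hence
$$\mathbf{Ric}(\mathbf g_1)=\ell\odot\mathcal O_2(\varepsilon^2)+\mathcal O_3(\varepsilon^2).$$
By (4.2) and two integrations in $v$ from $v=0$, a correction in $\mathcal O_2(\varepsilon^2)$ removes the first term.

*The induction.* Suppose that $E=\mathbf{Ric}(\mathbf g)\in\mathcal O_{j+1}(\varepsilon^2)$ with $j\ge2$. By the contracted Bianchi identity and (4.1),
$$\partial_v\big(E(\ell^\sharp,\cdot)-\tfrac12(\operatorname{tr}E)\ell\big)\in\mathcal O_{j+2}(\varepsilon^2).$$
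Since $E=0$ for $v\le0$, the same holds without $\partial_v$. In a null frame this means
$$E=\pi E+\ell\odot\mathcal O_{j+1}(\varepsilon^2)+\mathcal O_{j+2}(\varepsilon^2).$$
Solve $\mathcal TK=\pi\int_0^vE\,dv$. By (4.3), adding $K$ removes $\pi E$. By (4.2), a further correction in $\mathcal O_{j+1}(\varepsilon^2)$ removes the terms $\ell\odot\xi$. The new Ricci tensor lies in $\mathcal O_{j+2}(\varepsilon^2)$.

All corrections are multiplied by $\chi$. This is harmless, because the classes $\mathcal O_j(\varepsilon^2)$ coincide for $r\le3$. The integrations run in $v$, or towards smaller $r$, at fixed $n$. They therefore preserve the support property. ∎

### 4.4. The exact solution

Consider the region
$$\mathcal R=J^+(\Sigma)\cap\{v+(1+r)^{-1/2}\le6,\ t\le2\},$$
which is understood to include the past of $p$. From now on, the symbol estimates are required only for $|I|\le l+10$.

**Proposition 4.2.** *There is $\varepsilon_0>0$, depending only on $F$ and $m$, with the following property. Let $p$ be a regular point of size at most $K$ on $U$. Assume that its section lies in the sphere $d=0$ over the $1/10$-neighbourhood of $\Theta(U)$. Let $\varepsilon\le\varepsilon_0$. Then for all small $\delta$ there are local data $w'$ such that the following hold.*

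1. *The difference $w'-w$ is a shell of amplitude at most $C(K)\varepsilon$ plus a negligible term. It is supported in $d\ge0$, over that neighbourhood.*
2. *The spacetime of $w'$ contains $\mathcal R$ as a past set, with metric*
$$\mathbf g=\mathbf g_0+h^{lin}+\chi\,(H-f/r)+\mathcal O_2(\varepsilon^2). \tag{4.4}$$
3. *There is a closed future set $\mathcal Z$ for $\mathbf g_0$, disjoint from $I^-(p)$ and containing $\operatorname{supp}(w'-w)\cap B_3$, such that $\mathbf g=\mathbf g_0$ on $\mathcal R\setminus\mathcal Z$. On $\mathcal Z\cap\mathcal R$ we have $\operatorname{dist}(n,U)\le Cr^{-1/2}+o(1)$.*

*The statement is uniform when $w$ and $p$ vary in a smooth compact family.*

*Proof.* Apply Lemma 4.1 with $M=l+20$.

**The data.** In this paragraph we use unscaled lengths on $\Sigma$, but keep the rescaled $v$. On $\Sigma$ we have $\rho\simeq\delta^{-1}$. The data induced by $\mathbf g_a$ differ from $w$ by
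$$\big(H,\ -\tfrac12\,\delta^{-1}b\,\dot H\big)+\big(O(\delta^2),\ O(\delta)\big). \tag{4.5}$$
The error bounds persist under the fields $\mathcal V_\delta$, and $|H|=O(\delta)$.

Up to errors of the same kind, the first pair in (4.5) is a shell. Indeed, $\delta v$ equals $b$ times the distance to the section, up to $O(d^2)$. The area density of the section is the Jacobian of $\Theta/2$ with respect to $g$. By reflection symmetry, parallel transport preserves the azimuthal direction, and this determines the polarisation of $H$.

So $G_1$ and $G_2$ are explicit expressions in $F$, $b$, $\Theta^{-1}$ and the values of $g$ on the sphere. At the poles one uses that the quotient of the distances of $n$ and $\Theta(n)$ from the axis is smooth. The amplitude is therefore at most $C(K)\varepsilon$. The error terms in (4.5) occupy a layer of thickness $O(\delta)$, so they are negligible.

Cut (4.5) off between $v=8$ and $v=9$, and add it to $w$ to get $\tilde w$. By the Gauss–Codazzi equations, and since $H=0$ for $v\ge2$, we can write $\mathcal C(\tilde w)=f_1+f_2$ on $B_3$, where

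- $f_1=O(\delta^{M-2})$ is supported in $0\le v\le8$;
- $f_2=O(1)$ is supported in $7\le v\le9$.

By the trace theorem, $\int_{\{0\le v\le9\}}|\phi|\lesssim\delta\|\phi\|_{W^{1,4/3}}$. With background-dependent constants we obtain, for every $j$,
$$\|f_1\|_{\mathcal Y,j}\lesssim\delta^{M-1},\qquad \|f_2\|_{\mathcal Y,j}\lesssim\delta,\qquad \|\partial f_2\|_{\mathcal Y,j}\lesssim\delta^{1/4},$$
$$\|\tilde w\|_{\mathcal X,j}\lesssim1,\qquad \|\partial\tilde w\|_{\mathcal X,j}\lesssim\delta^{-3/4}.$$

Apply Lemma 3.1 first to $f_1$ and then to $f_2$. Both corrections are $O(\delta^{1/4})$ in the norms that define negligibility. The second one vanishes on $\{v\le6\}$, because shadows point outwards. The angular drift of a shadow in $B_4$ is less than $1/20$. This gives $w'$ and proves (1).

**The evolution.** Return to rescaled lengths. On $\Sigma\cap\mathcal R$, the data $w'$ differ from those of $\mathbf g_a$ by $O(\delta^{M-1})$, with all derivatives. Write $\mathbf g=\mathbf g_a+h$ and impose the wave gauge relative to $\mathbf g_a$. Take the initial lapse and shift from $\mathbf g_a$, and determine their time derivatives from the gauge condition. The reduced equations are
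$$\mathbf g^{\mu\nu}\partial_\mu\partial_\nu h=2\,\mathbf{Ric}(\mathbf g_a)+\mathcal O_1(\varepsilon)\,\partial h+\mathcal O_1(\varepsilon)\,h+N(h,\partial h),$$
with $N$ at least quadratic. The solution vanishes for $v\le0$.

Make the bootstrap assumption that $h$ and its derivatives of order at most $l+12$ are bounded by $(\varepsilon+\delta^{1/2})\rho^{-3}$. Since $H(\ell^\sharp,\cdot)=0$, we have $\mathbf g^{-1}(dv,dv)\in\mathcal O_2(\varepsilon)$. The function $v+(1+r)^{-1/2}$ has squared gradient
$$-(1+r)^{-3/2}+\tfrac14(1+r)^{-3}+O\big((\varepsilon+A\delta^{1/2})\rho^{-3/2}\big)<0 .$$
So the future boundary of $\mathcal R$ is spacelike.

Let $\mathcal E(t)$ be the square root of the usual energy of $\partial^Ih$, $|I|\le l+14$, on the level sets of $t$ in $\mathcal R$. These slices have thickness comparable to one, so the Poincaré and Sobolev inequalities hold uniformly. For bounded $|t|$ we include the $L^2$ norm of $h$ in the energy. With $\rho\simeq1+|t|$,
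$$\frac{d\mathcal E}{dt}\le\frac{C\varepsilon+A(\delta\rho)^{1/2}}{\rho}\,\mathcal E+\big(C\varepsilon^2+A(\delta\rho)^{1/2}\big)\rho^{1-M},$$
apart from a term $C\mathcal E$ on that bounded time interval. Initially, $\mathcal E\le A\delta^{M-2}$.

The term $A\delta^{1/2}\rho^{-1/2}$ integrates to $O(A(\delta\rho)^{1/2})$. If $C\varepsilon_0\le1$, Grönwall's inequality gives
$$\mathcal E\le\big(C\varepsilon^2+A(\delta\rho)^{1/2}\big)\rho^{2-M}.$$
For small $\varepsilon_0$ and $\delta$ this improves the bootstrap assumption, and the solution is smooth on $\mathcal R$. Each field $Z$ costs at most a factor $\rho$, so $h\in\mathcal O_2(\varepsilon^2)$. The constraints propagate the gauge, so $\mathbf g$ is vacuum. This proves (2).

**The support.** Let $\mathcal Z$ be the $\mathbf g_0$-causal future of the supports of $\mathbf g_a-\mathbf g_0$ and $w'-w$. By finite speed of propagation, $\mathbf g=\mathbf g_0$ outside $\mathcal Z$.

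Along a future-directed $\mathbf g_0$-causal curve in the slab,
$$v'\ge0,\qquad r'\lesssim v',\qquad r^2|n'|^2\lesssim v'\,(|r'|+v'),$$
with constants in $\mathcal O_0(1)$. Since $\int v'\le6$, the Cauchy–Schwarz inequality shows that $n$ moves by at most $Cr^{-1/2}+A\delta^{1/2}$ before the curve reaches radius $r$. This proves (3). ∎

## 5. The blue-shift

In this section we prove Proposition 2.2. Put
$$B=\frac1{2\pi}\,(I-3\,e_3\otimes e_3),$$
and fix a profile with $F(1,\omega)=\Pi_\omega B$. Apply Proposition 4.2. Let $p'$ be the point $X=(1,0)$, with the frame obtained by symmetric orthonormalisation of the coordinate frame.

### 5.1. The cone of $p'$

For $r\le10$, the metric is $\mathbf m+h^{lin}+O(\varepsilon^2)+o(1)$. There the cone of $p'$ is a small perturbation of the Minkowskian cone $v=1$.

For $r\ge10$, use $r$ as the parameter along the null geodesics. Their covectors are $\xi=\xi_v\,dv+\xi_r\,dr+\xi_A\,dn^A$, with $\xi_v$ near $1$ and $\xi_A$ bounded. Since $v$ is optical for $\mathbf g_0$ and $H(\ell^\sharp,\cdot)=0$, equation (4.4) gives
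$$\mathbf g^{vv},\ \mathbf g^{vr}-1,\ r\mathbf g^{vA}\in\mathcal O_2(\varepsilon),\qquad r^2\mathbf g^{AB},\ r\mathbf g^{rA},\ \mathbf g^{rr}\in\mathcal O_0(1).$$
The null condition can therefore be solved as
$$\xi_r=-\mathcal P(r,z),\qquad z=(v,n,\xi_v,\xi_A),\qquad \mathcal P\in\mathcal O_2(1).$$
Moreover $\mathcal P-\mathcal P^{lin}\in\mathcal O_2(\varepsilon^2)$, where $\mathcal P^{lin}$ is the same function for $\mathbf m+h^{lin}$.

The variable $z$ solves Hamilton's equations for $\mathcal P$. The right-hand side and its $z$-derivatives are integrable in $r$. Regarded as a function of the initial direction $n_0$, in $C^{l+6}$ and uniformly in $r$, the solution thus satisfies
$$z=z^{lin}+O(\varepsilon^2)+O(A\delta^{1/2}),\qquad z^{lin}=(1,n_0,1,0)+O(\varepsilon). \tag{5.1}$$

In particular the rays stay in $\mathcal R$, and $n_0\mapsto n$ is a diffeomorphism for each $r$. Hence $p'$ is regular.

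Let $\varphi(n_0)$ be the value of $n$ at $\Sigma$. There $dn^A(T)=O(\delta)$ and $\xi_r=O(\delta^2)$, so
$$\Theta'=\Theta\circ\varphi+o(1),\qquad b'=\xi_v\cdot b\circ\varphi+o(1).$$

### 5.2. The first-order effect

It remains to compute the limits of $n$ and $\xi_v$ as $r\to\infty$ for $\mathbf m+h^{lin}$, to first order in $\varepsilon$. They are the direction and the time component of the limiting Cartesian covector. The convergence is uniform together with its $\varepsilon$-derivatives, so we may linearise first.

The unperturbed ray is $X=(1-r,\,rn)$. The initial covector and the geodesic equation are
$$\xi(0)=\big(1,\ n+\tfrac12h^{lin}(p')\,n\big),\qquad \frac{d\xi_\mu}{dr}=\tfrac12\,\partial_\mu h^{lin}(n,n).$$
Along this ray the argument of $F$ is $1-r(1-\omega\cdot n)$. Integration in $r$ gives
$$\xi(\infty)-\xi(0)=\frac\varepsilon2\int_{S^2}(1,\omega)\,\frac{(\Pi_\omega B)(n,n)}{1-\omega\cdot n}\,d\omega+O(\varepsilon^2).$$

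These expressions are linear in the trace-free tensor $B$ and equivariant under $O(3)$. The frequency shift is therefore $\varepsilon c_1B(n,n)$ and the deflection is $\varepsilon c_2(Bn)^\perp$, where $\perp$ is the projection orthogonal to $n$. We find the two constants on examples, writing $c=\omega\cdot n$.

For $B=n\otimes n-I/3$ we have $(\Pi_\omega B)(n,n)=\frac12(1-c^2)^2$. Thus
$$\tfrac23c_1=\frac\pi2\int_{-1}^1(1-c^2)(1+c)\,dc=\frac{2\pi}3 ,\qquad\text{so}\quad c_1=\pi .$$

For $B=n\otimes n'+n'\otimes n$, with $n'$ a unit vector orthogonal to $n$, we have $(\Pi_\omega B)(n,n)=-c(1-c^2)\,\omega\cdot n'$. Also $\int\Pi_\omega B\,d\omega=\frac{8\pi}5B$, because $\Pi_\omega$ has rank $2$ on a $5$-dimensional irreducible representation. Thus
$$c_2=\frac{4\pi}5-\frac\pi2\int_{-1}^1c(1+c)(1-c^2)\,dc=\frac{2\pi}3 .$$

For our choice of $B$, we get $c_1B(n,n)=\alpha(n)$ and $c_2(Bn)^\perp=Y(n)$. Together with (5.1), this proves (2.3).

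### 5.3. Straightening the section

By (5.1), the section of $p'$ is a graph $d=\delta\,c(\theta)$. The function $c$ is bounded in $C^{l+6}$ as $\delta\to0$, and by $C(K)+o(1)$ in $C^{l-1}$.

Pull the data back by a radial diffeomorphism that is supported in $\{1/4<|x|<3/4\}$ and equals $d\mapsto d+\delta c(\theta)$ near $d=0$. This has three effects:

- The fixed smooth data $w$ change by a negligible term.
- The shell $G_i(s,\theta)$ becomes $G_i(s+c(\theta),\theta)$, up to a negligible term. Its amplitude is still at most $C(K)\varepsilon$.
- Negligible terms stay negligible. Indeed, $\Omega$ changes by combinations of the fields $\delta\partial_i$, and the error estimates of Section 4.4 hold for any number of fields.

The new section is the sphere $d=0$. This finishes the proof of Proposition 2.2. ∎

## 6. The collision

In this section we prove Proposition 2.3. We put $\tau=\log D$. The parameters are chosen in this order: $\varepsilon$ small, $\Lambda$ large, $D$ large, $\kappa$ small, and finally a length scale $\lambda\to0$. We set
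$$R=\varepsilon^2D/\Lambda,\qquad \delta=\lambda/R .$$

### 6.1. Two cones in Minkowski space

Take normal coordinates $(t,x',x_3)$ at $p$, with $x'\in\mathbb R^2$, and divide them by $\lambda$. As $\lambda\to0$, the background converges smoothly to the Minkowski metric
$$-du\,d\underline u+|dx'|^2,\qquad u=t-x_3,\quad \underline u=t+x_3 .$$

Let $\mathcal C_+$ be the past cone of the point $(u,x',\underline u)=(0,0,D)$. Its *rest frame* is given by the boosted coordinates $u'=Du$ and $\underline u'=\underline u/D$. In these coordinates the cone is
$$x'=sy,\qquad u'=-s|y|^2,\qquad \underline u'=1-s,\qquad s>0,\ y\in\mathbb R^2 .$$
Its induced metric is $s^2|dy|^2$. The radius and direction in the rest frame are
$$\hat r=\tfrac12s(1+|y|^2),\qquad n=\frac{(2y,\ |y|^2-1)}{1+|y|^2}.$$
Let $\mathcal C_-$ be the mirror image of $\mathcal C_+$ under $x_3\mapsto-x_3$.

Fix a smooth radial function $\Psi(y)$ that is positive for $|y|<1$, satisfies $\Delta\Psi(0)>0$, and equals $2(|y|^{-1}-1)$ for $|y|\ge\frac12$. The set $\{\Delta\Psi\le0\}$ is then a compact subset of $\{0<|y|<\frac12\}$.

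Let $S_+$ be the part in $\{x_3\le0\}$ of the section
$$s=1+2\Psi(y)/D$$
of $\mathcal C_+$, and let $S_-$ be its mirror image. As $D\to\infty$, the disc $S_+$ converges smoothly to $\{t=x_3=-\Psi(x'),\ |x'|\le1\}$.

Normalise the null normals of $S_+$ by $L_-=-\partial_{\hat r}$ and $\mathbf m(L_+,L_-)=-1$. The cone is shear-free, so the Gauss equation gives
$$\theta_-=-\frac2{\hat r},\qquad \theta_+=-\hat r\,s^{-2}\Delta\log s=-\frac{2\hat r}D\,\Delta\Psi+O(D^{-2}). \tag{6.1}$$
For large $D$, the disc $S_+$ is therefore trapped for $|y|\ge\frac12$.

**Smoothing the corner.** A surface is trapped exactly when its mean curvature vector $\vec H$ is past-directed timelike. Near the common boundary circle, $S_+\cup S_-$ is given by
$$t=T_1(|x_3|),\qquad |x'|=T_2(|x_3|),$$
where $T_1,T_2$ are smooth and $(T_1',T_2')(0)\to(-1,-\frac12)$ as $D\to\infty$.

Replace $|x_3|$ by $\psi_\nu(x_3)=\nu\psi(x_3/\nu)$. Here $\psi$ is smooth and even, $\psi(x)=|x|$ for $|x|\ge1$, and $\psi''>0$ on $(-1,1)$. The tangent vector $\tau_\nu$ of the new profile curve has squared length $1-(T_1'^2-T_2'^2)\psi_\nu'^2>0$, so the surface is spacelike. Its mean curvature vector is
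$$\vec H=\frac{\psi_\nu''}{|\tau_\nu|^2}\,\big(T_1'\partial_t+T_2'\partial_{|x'|}\big)^\perp+\vec H_0(\psi_\nu,\psi_\nu').$$

The normal projection in the first term is past-directed timelike. The vector $\vec H_0$ is continuous and bounded, and for $\psi_\nu'=\pm1$ it is the mean curvature vector of one of the two discs. So $\vec H_0$ is past-directed timelike when $|\psi_\nu'|$ is near $1$. Elsewhere $\psi_\nu''\gtrsim\nu^{-1}$, and the first term dominates.

For small $\nu$ we obtain a smooth embedded spacelike sphere $S$. It is trapped in Minkowski space except on the two central discs $|y|\le\frac12$.

### 6.2. The two beams

Let $p_+$ be the point at rest-frame time $3/R$ before the vertex of $\mathcal C_+$, equipped with the rest frame. Define $p_-$ by reflection. For small $\lambda$, both points are regular. In the coordinates of Section 4 based at $p_+$, the cone $\mathcal C_+$ becomes $\{v=3\}$ as $\lambda\to0$.

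Fix a profile $F$ supported in $|y|\le\frac34$, with $\int|F|^2ds>0$ for $0<|y|\le\frac12$. Use its mirror image at $p_-$.

**The size of $p_\pm$.** Consider the ray with label $y$ and unit frequency in the rest frame. In the frame of $p$, it has
$$\text{direction}\ \ \frac{(2y/D,\ |y|^2/D^2-1)}{1+|y|^2/D^2},\qquad \text{frequency}\ \ \frac{D+|y|^2/D}{1+|y|^2}.$$
Compose with (2.2) at $\sigma=\log D$. As $D\to\infty$, the resulting initial direction and frequency converge smoothly on $|y|\le1$ to
$$\frac{(2y,-1)}{(1+4|y|^2)^{1/2}}\qquad\text{and}\qquad\frac{(1+4|y|^2)^{3/4}}{1+|y|^2}.$$
Thus the blue-shift cancels the boost, for both beams at once.

For $\kappa$ and $\lambda$ small depending on $D$, the sizes of $p_\pm$ on the supports of the profiles are bounded by a universal constant $K_*$. The $1/10$-neighbourhoods of the corresponding caps on $\Sigma$ lie in opposite open hemispheres. Fix $\varepsilon\le\varepsilon_0$ with $2C(K_*)\varepsilon\le a$.

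**The data.** The sections of $p_\pm$ are $O(\lambda)$-close to the sphere $d=0$ in every $C^j$. After pulling back by a diffeomorphism that is $O(\lambda)$-close to the identity, each section lies in that sphere over the neighbourhood of its cap. This changes $w$ by a negligible term.

Apply Proposition 4.2 at $p_+$ and at $p_-$ separately. We obtain data $w_\pm$, metrics $\mathbf g_\pm$ and sets $\mathcal Z_\pm$. The two perturbations have disjoint supports. Hence
$$w'=w_++w_--w$$
are local data, and $w'-w$ has the required form.

### 6.3. The expansions behind a beam

We work with $\mathbf g_+$, in the coordinates of Section 4, where $r=R\hat r$. We suppress terms that vanish as $\lambda\to0$. By (4.4),
$$\mathbf g_+=\mathbf m+H+G,\qquad H=f/r,\qquad G=O(r^{-2}),$$
and derivatives of $G$ tangent to the cones gain a factor $r^{-1}$.

At order $r^{-2}$, the vacuum equations read
$$\sigma(\ddot G)+\partial_v(\text{terms linear in }H)+\big(\tfrac12H\cdot\ddot H+\tfrac14|\dot H|^2\big)\,\ell\otimes\ell=O(r^{-3}).$$
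Integrate over $0\le v\le3$. Since $H$ vanishes near both endpoints, on $v=3$ we get
$$\dot G(\ell^\sharp,\cdot)-\tfrac12(\operatorname{tr}\dot G)\,\ell=\tfrac14\Big(\int|\dot H|^2dv\Big)\ell+O(r^{-3}).$$
Evaluate this on $L_+$. Using $\ell(L_+)=1$ and $\operatorname{tr}\dot G=2\dot G(\ell^\sharp,L_+)+\operatorname{tr}_S\dot G$, we find
$$\operatorname{tr}_S\dot G=-\tfrac12\int|\dot H|^2dv+O(r^{-3}).$$

On vectors tangent to $S_+$, the Christoffel symbols differ from the Minkowskian ones by $-\frac12\dot G\,\ell^\sharp+O(r^{-3})$. The surface $S_+$ is uniformly smooth at scale $R$. So $\theta_+$ changes by $\frac12\operatorname{tr}_S\dot G+O(R^{-3})$.

Return to the units of Section 6.1 and use $\dot H=2\pi\varepsilon F/r$. With (6.1) and $R=\varepsilon^2D/\Lambda$, we obtain
$$D\theta_+=-2\hat r\,\Delta\Psi-\frac{\pi^2\Lambda}{\hat r^2}\int|F(s,n)|^2ds+O(D^{-1}),\qquad \theta_-=-\frac2{\hat r}+O(D^{-1}).$$
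The constants depend on $\varepsilon$ and $\Lambda$.

Choose $\Lambda$ so large that the sum of the first two terms in $D\theta_+$ is negative for $|y|\le1$. This is possible because $\int|F|^2ds$ is bounded below on $\{\Delta\Psi\le0\}$. For large $D$ and small $\lambda$, both expansions are then negative on $S_+$.

By Proposition 4.2(3), $\mathcal Z_+$ meets $S_+$ only where $|y|\le0.8$, and it does not meet the smoothed collar. Hence $S\cap\{x_3\le0\}$ is trapped for $\mathbf g_+$. Likewise $S\cap\{x_3\ge0\}$ is trapped for $\mathbf g_-$.

### 6.4. The beams do not interact in the past of $S$

We claim that the causal past of $S\cap\{x_3\le0\}$ for $\mathbf g_+$ is disjoint from $\mathcal Z_-$.

First, the half-surface itself avoids $\mathcal Z_-$. Its points with $|y|\le0.9$ have $\underline u=-2\Psi\le-c$ for a universal $c>0$, so they lie in $I^-(p_-)$. The remaining points have $|x'|\ge0.85$, so their direction from $p_-$ is outside the beam.

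A past-directed $\mathbf g_+$-causal curve that is outside $\mathcal Z_+$ stays outside, and is then $\mathbf g_0$-causal. From then on it cannot enter $\mathcal Z_-$. It therefore suffices to show that a curve starting in $S_+\cap\mathcal Z_+$ remains in $I^-(p_-)$ for as long as it is in $\mathcal Z_+$.

Use the rest frame of $\mathcal C_+$. On bounded sets, $I^-(p_-)$ contains $\{\underline u'<-C/D^2\}$. The curve starts at a point with $\underline u'\le-c/D$. Parametrise it by the elapsed rest-frame time $\sigma$, and first let $\sigma\le10$.

There $\mathbf g_+-\mathbf m=O(1/R)$, so
$$\frac{d\underline u'}{d\sigma}\le\frac CR .$$
The null covectors $d\underline u'$ and $d(v/R)$ are uniformly transversal for $|y|\le1$. Their sum is uniformly timelike, so
$$\frac{d}{d\sigma}\Big(\underline u'+\frac vR\Big)\le-c .$$
Since $0\le v\le6$ in $\mathcal Z_+\cap\mathcal R$, these inequalities give
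$$\underline u'(\sigma)-\underline u'(0)\le\min\Big(\frac{C\sigma}R,\ \frac6R-c\sigma\Big)\le\frac{C'}{R^2}.$$
As $R$ is proportional to $D$, the curve stays in $I^-(p_-)$ when $D$ is large.

For $\sigma\ge10$, the curve has $\hat r\ge9$ and $|y|\le0.8$. The generator of the level set of $v$ through such a point passes through $\hat r=5$ at a point with $\underline u'\le-1$. That point lies in $I^-(p_-)$, and so does its past. This proves the claim.

### 6.5. Conclusion

By the claim and compactness, the half $S\cap\{x_3\le0\}$ lies in an open past set $\mathcal U_+$ for $\mathbf g_+$ that avoids $\mathcal Z_-$. In the same way, the other half lies in an open past set $\mathcal U_-$ for $\mathbf g_-$ that avoids $\mathcal Z_+$.

On $\mathcal U_+\cap\mathcal U_-$ both metrics equal $\mathbf g_0$. They therefore define a single vacuum metric on $\mathcal U_+\cup\mathcal U_-$. Every past inextendible causal curve in this set reaches $\Sigma\cap B_1$, and the induced data there are $w'$.

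Thus $\mathcal U_+\cup\mathcal U_-$ is a development of $w'$ that contains the trapped sphere $S$. It embeds in the maximal development. This finishes the proof of Proposition 2.3, and hence of Theorem 2.1. ∎
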